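\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{Maximal representations and holomorphicity, arbitrary lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a maximal representation of a lattice acting on an irreducible Hermitian symmetric space other than the Poincar\'e disc admits an equivariant tight totally geodesic map, which is holomorphic or antiholomorphic. The lattice need not be uniform and the codomain is arbitrary. This extends the theorem of Hamlet and Hamlet--Okuda on tight maps, and settles the rigidity conjecture for maximal representations of complex hyperbolic lattices, previously known for uniform lattices.
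\end{abstract}

\maketitle

\section{Introduction}

For $i=1,2$, let $\X_i$ be a Hermitian symmetric space of noncompact type with K\"ahler form $\omega_i$. Let $G_i$ be the identity component of its isometry group and $\kappa_i\in H^2_{cb}(G_i,\R)$ the bounded K\"ahler class. If $\Gamma<G_1$ is a lattice, averaging over $\Gamma\backslash G_1$ defines the transfer map $T\colon H^2_b(\Gamma,\R)\to H^2_{cb}(G_1,\R)$. Every homomorphism $\rho\colon\Gamma\to G_2$ satisfies
\begin{equation}\label{MW}
\|T\rho^*\kappa_2\|\leq\|\kappa_2\|,
\end{equation}
and $\rho$ is called \emph{maximal} when the two sides agree. For irreducible $\X_1$ we have $T\rho^*\kappa_2=i_\rho\kappa_1$, where $i_\rho$ is the Toledo invariant, and \eqref{MW} is the Milnor--Wood inequality of Burger--Iozzi \cite{BI07}.

The basic examples come from tight maps, introduced by Burger--Iozzi--Wienhard \cite{BIW09}. A totally geodesic map $f\colon\X_1\to\X_2$ is \emph{tight} if $f^*\omega_2$ and $\omega_2$ have the same supremum of integrals over geodesic triangles. A representation that admits an equivariant totally geodesic map is maximal exactly when this map is tight. Hamlet, and Hamlet--Okuda for the remaining exceptional codomains, proved the following.

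\begin{thm}[\cite{Ham14,HO}]\label{old}
Suppose that $\X_1$ and $\X_2$ are irreducible and that $\X_1$ is not the Poincar\'e disc. Then every tight totally geodesic map $\X_1\to\X_2$ is holomorphic or antiholomorphic.
\end{thm}

Hamlet--Pozzetti \cite{HP} extended this to reducible spaces. These results say nothing about a maximal representation until a totally geodesic map has been found. For irreducible lattices of higher rank, Margulis superrigidity provides one. For lattices in $\SU(n,1)$, $n\geq2$, superrigidity fails, but it has been conjectured to hold for maximal representations; see \cite[Section 1]{Poz}. For codomains of rank one this is due to Corlette \cite{Cor} when the lattice is uniform, and to Burger--Iozzi \cite{BI08} and Koziarz--Maubon \cite{KM08} in general. For uniform lattices the conjecture was proved by Koziarz--Maubon \cite{KM17} for classical codomains and by Chaput--Maubon \cite{CM} for exceptional ones. For nonuniform lattices and codomains of higher rank, the best result we know of is that of Pozzetti \cite{Poz}. It treats Zariski dense representations into $\PU(p,q)$, $p\neq q$, and more generally representations into $\SU(p,q)$ whose Zariski closure has no factor of tube type.

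We prove the statement for all lattices and all codomains.

\begin{thm}\label{main}
Let $\X_1$ and $\X_2$ be Hermitian symmetric spaces of noncompact type and let $\Gamma<G_1$ be a lattice. If $G_1$ has factors $\PU(1,1)$, assume that $\Gamma$ does not project discretely to any of them. Let $\rho\colon\Gamma\to G_2$ be maximal. Then
\begin{enumerate}
\item there is a unique $\rho$-equivariant totally geodesic map $f\colon\X_1\to\X_2$, and it is tight;
\item $f$ is holomorphic or antiholomorphic in each irreducible factor of $\X_1$ other than a disc.
\end{enumerate}
\end{thm}

\begin{cor}\label{conj}
Let $\Gamma<\SU(n,1)$, $n\geq2$, be any lattice and let $\rho\colon\Gamma\to G_2$ be maximal. Then $\rho(\gamma)=\sigma(\gamma)\chi(\gamma)$, where $\sigma\colon\SU(n,1)\to G_2$ is the homomorphism of a tight holomorphic or antiholomorphic map, and $\chi$ is a homomorphism into a compact group centralizing the image of $\sigma$. In particular no such $\rho$ exists if $\X_2$ is of tube type.
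\end{cor}

Theorem \ref{old} is the case of Theorem \ref{main} in which $f$ is given in advance. We do not use it: Lemma \ref{holo} reproves it, for reducible spaces as well, by one argument that covers classical and exceptional codomains alike. The main new step is Lemma \ref{extremal}, which does not involve a codomain. It says that, for a complex hyperbolic lattice, the transfer strictly decreases the norm of every class in $H^2_b(\Gamma,\R)$ that is not a multiple of the K\"ahler class.

Theorem \ref{main} and the classification of tight holomorphic maps \cite{Ham13} describe all maximal representations, up to the compact part, when $\X_1$ is irreducible and not the disc. The disc has to be excluded, from (1) because of Teichm\"uller theory and from (2) because of the irreducible representations $\mathfrak{sl}(2,\R)\to\mathfrak{sp}(2m,\R)$. Nor can maximality be weakened to $\|\rho^*\kappa_2\|=\|\kappa_2\|$. A lattice in $\SU(2,1)$ found by Livn\'e surjects onto a free lattice in $\PU(1,1)$ (see \cite[Section 1]{Poz}), and such a surjection preserves the norm of $\kappa_2$ \cite{BIW09}.

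\section{Preliminaries}

This section fixes conventions and states the results that we quote. Cohomology has real coefficients. Metrics are scaled so that each irreducible factor has minimal holomorphic sectional curvature $-1$, and $r_i$ denotes the rank of $\X_i$.

\subsection{Totally geodesic maps and the K\"ahler class}

Let $\X=\prod\X^k$ be the decomposition of a Hermitian symmetric space into irreducible factors, with K\"ahler forms $\omega^k$, and let $G$ be the identity component of its isometry group. The invariant $2$-forms on $\X$ are the sums $\sum\tau_k\omega^k$. Integration over geodesic triangles identifies them with $H^2_{cb}(G)$, and
\begin{equation}\label{norm}
\Big\|\sum\tau_k\omega^k\Big\|=\sup_\Delta\int_\Delta\sum\tau_k\omega^k=\pi\sum|\tau_k|\rk\X^k;
\end{equation}
see \cite{DT,CO} and \cite[Section 2]{BIW09}. The transfer does not increase norms and is a left inverse of restriction. Restricting a class to a subgroup of finite index does not change its transfer \cite[Section 8.6]{Mon}.

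A totally geodesic map $f\colon\X_1\to\X_2$ corresponds, once a base point is chosen, to a homomorphism $\varphi\colon\g_1\to\g_2$ that respects the Cartan involutions. The form $f^*\omega_2$ is invariant. If $f$ is $\rho$-equivariant, then $\rho^*\kappa_2$ is the restriction to $\Gamma$ of the class of $f^*\omega_2$. So, by \eqref{norm}, $\rho$ is maximal if and only if $f$ is tight.

\subsection{Restricted roots and discs}\label{roots}

Let $\g=\mathfrak k+\mathfrak p$ be the Lie algebra of $G$, with Cartan involution $\theta$ and real rank $r$. Let $Z\in\mathfrak k$ induce the complex structure, and let $\fa\subset\mathfrak p$ be maximal abelian. By the theorems of Harish-Chandra and Moore \cite{Moo}, $\fa$ has a basis $H_1,\dots,H_r$, with dual basis $e_1,\dots,e_r$, such that:
\begin{enumerate}
\item Every restricted root is of the form $\pm e_j$, $\pm2e_j$ or $\pm e_j\pm e_k$.
\item Each $H_j$ lies in a simple factor of $\g$. Unless this factor is $\mathfrak{su}(1,1)$, it has a root $e_j$ or a root $e_j-e_k$ with $k\ne j$.
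\item There are $E_j\in\g_{2e_j}$ such that the $(H_j,E_j,-\theta E_j)$ are commuting $\mathfrak{sl}_2$-triples, which define a holomorphic isometric embedding of a polydisc.
\end{enumerate}
In particular the $H_j$ are orthogonal, and their common length does not depend on $\g$.

We say that $E\in\g$ \emph{defines a disc} if $H=[E,-\theta E]$ satisfies $[H,E]=2E$. Then $(H,E,-\theta E)$ gives a homomorphism $\mathfrak{sl}(2,\R)\to\g$, possibly zero, and so a totally geodesic map from the Poincar\'e disc. The K\"ahler form pulls back to a multiple of the area form. We call this multiple the \emph{degree} of $E$.

\begin{lma}\label{degree}
The degree is the restriction of a linear form $\ell$ on $\g$. This form satisfies $\ell(E_j)=1$ and vanishes on $\g_\alpha$ for every root $\alpha\notin\{\pm2e_1,\dots,\pm2e_r\}$. If $E$ defines a disc, then $|\ell(E)|\leq r$.
\end{lma}

\begin{proof}
Let $B$ be the invariant form on $\g$ that extends the metric on $\mathfrak p$. The K\"ahler form is $\omega(X,Y)=B(Z,[X,Y])$. The degree is a fixed multiple of $\omega(H,E-\theta E)=4B(Z,E)$, which is linear in $E$. As the polydisc is holomorphic, $Z$ differs from a combination of the $E_j+\theta E_j$ by an element centralizing $\fa$. This gives the vanishing. The equality $\ell(E_j)=1$ follows from (3), and the bound from \eqref{norm}.
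\end{proof}

\subsection{Chains and the Cartan invariant}\label{chains}

In this subsection and the next, $G=\SU(n,1)$ with $n\geq2$. Let $\Gamma<G$ be a lattice, and normalize Haar measure so that $\Gamma\backslash G$ has mass one. Let $S$ be the sphere of null lines in $\C^{n,1}$ and $S^{(k)}$ the manifold of $k$-tuples of distinct points of $S$. The null lines in a complex plane of signature $(1,1)$ form a circle, called a \emph{chain}. Two distinct points lie on exactly one chain. The Cartan invariant
\[
c_0(x,y,z)=\tfrac2\pi\arg\big(-\langle x,y\rangle\langle y,z\rangle\langle z,x\rangle\big)
\]
is a smooth alternating $G$-invariant cocycle on $S^{(3)}$. Its range is $[-1,1]$, and $|c_0|=1$ exactly on triples that lie on a chain \cite[Section 7.1]{Gol}.

By Burger--Monod \cite{BM,Mon}, $H^2_b(\Gamma)$ is isometrically isomorphic to the space of $\Gamma$-invariant alternating cocycles in $L^\infty(S^3)$, and similarly for $H^2_{cb}(G)$. In this model the K\"ahler class is $\pm\pi c_0$, and
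\[
Tc(\tau)=\int_{\Gamma\backslash G}c(g\tau)\,dg\qquad\text{for almost every }\tau\in S^3 .
\]

Let $\mathcal C$ be the manifold of planes of signature $(1,1)$. Fix $P\in\mathcal C$, with stabilizer $Q$, and put $R=\SU(P)\cong\SU(1,1)$. Then $\mathcal C=G/Q$ and $\g=\operatorname{Lie}(Q)\oplus\fq$, where $\fq$ consists of the elements that map $P$ into $P^\perp$ and $P^\perp$ into $P$. We have
\[
\fq\cong T_P\mathcal C\cong\operatorname{Hom}_\C(P,P^\perp),\qquad[\fq,\fq]\subset\operatorname{Lie}(Q).
\]

\subsection{Invariant measures}

Ratner's theorem \cite{Rat} states that an ergodic $R$-invariant probability measure on $\Gamma\backslash G$ is the $L$-invariant measure on a closed orbit $\Gamma gL$, for some closed connected subgroup $L\supset R$. Its use in the study of maximal representations goes back to \cite{KM17}.

Let $\mathcal W$ be the set of proper subspaces of $\C^{n,1}$ that are spanned by fixed points in $S$ of loxodromic elements of $\Gamma$. This set is countable and $\Gamma$-invariant. Put
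\[
\Sigma=\{\Gamma g:\ gP\subset W\text{ for some }W\in\mathcal W\}.
\]

\begin{lma}\label{ratner}
A finite $R$-invariant measure on $\Gamma\backslash G$ that gives no mass to $\Sigma$ is a multiple of Haar measure.
\end{lma}

\begin{proof}
By ergodic decomposition it suffices to show that an orbit $\Gamma gL$ as above, with $L\neq G$, lies in $\Sigma$. By Lemma \ref{intermediate} in the appendix, $L$ preserves a proper subspace $W\supset P$ and contains $\SU(W)$. So $L\to\PU(W)$ is onto with compact kernel, and the lattice $g^{-1}\Gamma g\cap L$ of $L$ maps to a lattice in $\PU(W)$. The fixed points of the loxodromic elements of this lattice are dense among the null lines of $W$, so they span $W$. Hence $gW\in\mathcal W$, and $gLP\subset gW$.
\end{proof}

\subsection{Properties of Zariski closures}

We need three known theorems.

\begin{thm}[{\cite[Theorem 7.1]{BIW09}}]\label{structure}
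Let $\rho$ be a continuous homomorphism from a locally compact second countable group to $G_2$ with $\|\rho^*\kappa_2\|=\|\kappa_2\|$. Then the Zariski closure $\mathbf L$ of its image is reductive, the group $L=\mathbf L(\R)^\circ$ has compact centralizer in $G_2$, and the symmetric space of $L$ is Hermitian.
\end{thm}

\begin{thm}[\cite{BIW07}]\label{kahler}
Let $\Gamma<\PU(n,1)$ be a lattice. Let $L$ and $L'$ be simple adjoint Hermitian Lie groups, with bounded K\"ahler classes $\kappa_L$ and $\kappa_{L'}$. Let $\rho\colon\Gamma\to L$ and $\rho'\colon\Gamma\to L'$ have Zariski dense images.
\begin{enumerate}
\item If $L$ is of tube type, the cocycle in $L^\infty(S^3)$ that represents $\rho^*\kappa_L$ has finite essential range.
\item If neither group is of tube type and $\rho^*\kappa_L$, $\rho'^*\kappa_{L'}$ are linearly dependent over $\mathbb Z$, then $\rho$ is the composition of $\rho'$ with a Lie group isomorphism $L'\to L$.
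\end{enumerate}
\end{thm}

Part (2) is the K\"ahler rigidity theorem of \cite{BIW07}, which extends \cite{BI04}. Part (1) combines three facts from the same paper. There is an equivariant measurable map from $S$ to the Shilov boundary of $L$ that sends almost every pair to a transverse pair. The class $\rho^*\kappa_L$ is represented by the pullback of the Bergmann cocycle under this map. In tube type, that cocycle takes finitely many values on pairwise transverse triples.

\begin{thm}[{Margulis; see \cite[Theorem 5.1.2]{Zim}}]\label{margulis}
Let $\Gamma$ be an irreducible lattice in a connected adjoint semisimple group $G$ of real rank at least two without compact factors. A homomorphism with Zariski dense image from $\Gamma$ to a simple adjoint Hermitian Lie group extends continuously to $G$.
\end{thm}

\section{Proof of the Main Theorem}

The two parts of Theorem \ref{main} rest on the two lemmas below. The first produces the totally geodesic map and the second shows that it is holomorphic.

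\begin{lma}\label{extremal}
Let $\Gamma<\PU(n,1)$, $n\geq2$, be a lattice. If $\alpha\in H^2_b(\Gamma)$ satisfies $\|T\alpha\|=\|\alpha\|$, then $\alpha$ is a multiple of the restriction of the bounded K\"ahler class.
\end{lma}

\begin{lma}\label{holo}
A tight totally geodesic map $f\colon\X_1\to\X_2$ is holomorphic or antiholomorphic in each irreducible factor of $\X_1$ other than a disc.
\end{lma}

The starting point for Lemma \ref{extremal} is the observation of \cite{BI08,Poz} that maximality forces a cocycle to be extremal on chains. We use the first and second derivatives at these extrema to turn the cocycle into a closed $2$-form on $\mathcal C$ whose coefficients are $R$-invariant finite measures. Ratner's theorem then identifies these measures.

\begin{proof}[Proof of Lemma \ref{extremal}]
Replace $\Gamma$ by its preimage in $G=\SU(n,1)$ and use the notation of Subsection \ref{chains}. We may assume $\alpha\ne0$. After scaling, $\alpha$ is a $\Gamma$-invariant alternating cocycle $c\in L^\infty(S^3)$ with
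\[
|c|\leq1,\qquad Tc=c_0 .
\]
We must show that $c=c_0$.

\emph{Step 1: smoothing.} For real $u\in C_c^\infty(\Gamma\backslash G)$ and $h\in G$ put
\[
I(u)=\int_{\Gamma\backslash G}u(g)\,dg,\qquad c_u(\tau)=\int_{\Gamma\backslash G}u(g)c(g\tau)\,dg,\qquad u^h(g)=u(gh^{-1}).
\]
Then $c_{u^h}=h^*c_u$. Let $\psi(x,y)=\int_Sc(x,y,w)\,dw$, for the round probability measure on $S$. The function $\psi$ is bounded and antisymmetric. Integrating the cocycle identity gives $c(x,y,z)=\psi(x,y)+\psi(y,z)+\psi(z,x)$ almost everywhere. Choose $\tilde u\in C_c^\infty(G)$ with $u(\Gamma g)=\sum_{\gamma}\tilde u(\gamma g)$, and set
\[
\psi_u(x,y)=\int_G\tilde u(g)\psi(gx,gy)\,dg .
\]
Since $G$ is transitive on $S^{(2)}$, this is a smooth function on $S^{(2)}$: its pullback to $G$ is the convolution of a test function with a bounded function. By Fubini's theorem,
\[
c_u(x,y,z)=\psi_u(x,y)+\psi_u(y,z)+\psi_u(z,x)
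\]
almost everywhere. From now on $c_u$ denotes this smooth alternating function on $S^{(3)}$.

Suppose that $0\leq u\leq1$. Since $1-c\geq0$ and $Tc=c_0$, we have
\begin{equation}\label{squeeze}
0\leq I(u)-c_u\leq1-c_0
\end{equation}
almost everywhere, and hence on all of $S^{(3)}$. Thus $c_u$ attains its maximum $I(u)$ wherever $c_0=1$. Being alternating, it attains its minimum $-I(u)$ wherever $c_0=-1$.

Any $u$ with $|u|\leq1$ is a difference of two test functions with values in $[0,1]$, namely $(u_0\pm u)/2$, where $u_0$ is a cutoff equal to $1$ on the support of $u$. So for every $u$,
\begin{equation}\label{crit}
c_u=I(u)c_0\quad\text{and}\quad dc_u=0\qquad\text{at each triple on a chain.}
\end{equation}

\emph{Step 2: a closed form on $\mathcal C$.} For $(x,y)\in S^{(2)}$, $v\in T_xS$ and $w\in T_yS$ let
\[
b_u(v,w)=\partial_v\partial_w\psi_u(x,y)=\partial_v\partial_wc_u(x,y,z),
\]
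where $z\neq x,y$ is arbitrary. Define a $2$-form on $S^{(2)}$ by
\[
\eta_u\big((v,w),(v',w')\big)=b_u(v,w')-b_u(v',w).
\]
It is closed, because it is the exterior derivative of the partial differential $d_y\psi_u$.

Let $C$ be the chain through $x$ and $y$, and take $z\in C$. By \eqref{crit}, $\partial_vc_u(x,y',z)=0$ for all $y'\in C$ near $y$. Hence $b_u(v,w)=0$ if $w\in T_yC$. In the same way $b_u(v,w)=0$ if $v\in T_xC$.

Consider the fibre bundle $S^{(2)}\to\mathcal C$, $(x,y)\mapsto x\oplus y$. Its vertical space is $T_xC\oplus T_yC$, which we have just shown to lie in the kernel of $\eta_u$. Its fibre consists of the ordered pairs of distinct points of a circle, and is connected. Therefore $\eta_u$ is the pullback of a closed $2$-form $\Omega_u$ on $\mathcal C$. This form is determined by $c_u$, so it is linear in $u$ and satisfies $\Omega_{u^h}=h^*\Omega_u$. Put
\[
m(u)=\Omega_u(P)\in\Lambda^2\fq^* .
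\]

\emph{Step 3: $m$ is a finite $R$-invariant measure.} Fix a triple $(x,y,z)$ on the chain of $P$ with $c_0(x,y,z)=1$. If $0\le u\le1$, all terms of \eqref{squeeze} vanish at this triple. So the Hessians there satisfy
\[
0\leq-\operatorname{Hess}c_u\leq-\operatorname{Hess}c_0 .
\]
Thus $\operatorname{Hess}c_u$ is bounded independently of $u$. The same then holds for its mixed block $b_u$, and so for $m(u)$. It follows that the set
\[
\mathcal B=\{m(u):\ \sup|u|\leq1\}
\]
is bounded. By the Riesz theorem, $m$ is a finite measure on $\Gamma\backslash G$ with values in $\Lambda^2\fq^*$.

For $h\in R$ we have $m(u^h)=h^*m(u)$. Hence $R$ preserves $\mathcal B$, and acts on its span through a bounded group. As $R$ is connected, simple and noncompact, this action is trivial. Therefore $m(u^h)=m(u)$ for all $h\in R$.

\emph{Step 4: $m$ gives no mass to $\Sigma$.} This is the usual support argument for closed currents; compare \cite[4.1.20]{Fed}. Regard elements of $\fq$ as left invariant vector fields on $G$. The pullback of $\Omega_u$ to $G$, evaluated at $h$ on $X_2,X_3\in\fq$, is $m(u^h)(X_2,X_3)$. This pullback is closed, and its kernel contains $[\fq,\fq]$. Its exterior derivative at the identity therefore gives
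\[
\sum_{\text{cyclic}}m(X_1u)(X_2,X_3)=0\qquad(X_1,X_2,X_3\in\fq).
\]
Lift $m$ to a left $\Gamma$-invariant measure on $G$. Write the lift as $A\mu$, where $\mu$ is a positive Radon measure and $A\colon G\to\Lambda^2\fq^*$ has norm one. For a function $\phi$ on $G$, let $D\phi(g)\in\fq^*$ be the form $X\mapsto X\phi(g)$. The last identity becomes
\begin{equation}\label{closed}
\int_GD\phi\wedge A\,d\mu=0\qquad\text{for all }\phi\in C_c^\infty(G).
\end{equation}

Let $W\in\mathcal W$, and let $\xi\neq0$ be a complex linear form vanishing on $W$. For a basis $p_1,p_2$ of $P$ define
\[
F=(F_1,\dots,F_4)\colon G\to\C^2=\R^4,\qquad F(g)=\big(\xi(gp_1),\xi(gp_2)\big).
\]
The set $N=F^{-1}(0)$ contains every $g$ with $gP\subset W$. If $g\in N$, then $\xi\circ g$ vanishes on $P$, so it is nonzero on $P^\perp$. Since $\fq\cong\operatorname{Hom}_\C(P,P^\perp)$, the map
\[
\fq\to\C^2,\qquad X\mapsto XF(g)=\big(\xi(gXp_1),\xi(gXp_2)\big)
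\]
is onto. So $DF_1,\dots,DF_4$ are linearly independent at each point of $N$.

Take $\zeta\in C_c^\infty(\R^4)$ equal to $1$ near $0$, and apply \eqref{closed} to $\phi_\varepsilon=\phi\,F_i\,\zeta(F/\varepsilon)$. The forms $D\phi_\varepsilon$ are supported in a fixed compact set. They are uniformly bounded as $\varepsilon\to0$, because $F_i=O(\varepsilon)$ on their support. They converge pointwise to $\phi\,DF_i$ on $N$ and to $0$ off $N$. By dominated convergence, $\int_N\phi\,DF_i\wedge A\,d\mu=0$ for all $\phi$. Thus $DF_i\wedge A=0$ for $i=1,\dots,4$, $\mu$-almost everywhere on $N$.

A nonzero $2$-form is annihilated by wedge product with at most two independent $1$-forms. Hence $\mu(N)=0$. As $\mathcal W$ is countable, the total variation of $m$ vanishes on $\Sigma$.

\emph{Step 5: conclusion.} By Steps 3 and 4, Lemma \ref{ratner} applies to the positive and negative parts of each coordinate of $m$. So $m(u)=I(u)m_0$ for some $m_0\in\Lambda^2\fq^*$.

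Suppose that $I(u)=0$. Then $(h^*\Omega_u)(P)=m(u^h)=0$ for all $h\in G$, so $\Omega_u=0$ and $b_u=0$. For $v\in T_xS$, the function $y\mapsto\partial_vc_u(x,y,z)$ is therefore constant on the connected set $S\setminus\{x,z\}$. By \eqref{crit} it vanishes on the chain through $x$ and $z$, so it is zero. Thus $c_u(x,y,z)$ does not depend on $x$. Taking $x$ on the chain through $y$ and $z$, and using \eqref{crit} again, we get $c_u=0$.

For $\phi\in L^1(S^3)$, the continuous function $g\mapsto\int c(g\tau)\phi(\tau)\,d\tau$ on $\Gamma\backslash G$ is thus orthogonal to all test functions of mean zero. So it is constant. This means that $c$ is $G$-invariant, and then $c=Tc=c_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{holo}]
Let $\varphi\colon\g_1\to\g_2$ correspond to $f$, and choose $\fa_2\supset\varphi(\fa_1)$. In the notation of Subsection \ref{roots}, write $H_j,E_j,e_j$ for the data of $\g_1$, and $H_i',E_i',e_i',\ell$ for the data of $\g_2$. Put
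\begin{gather*}
\lambda_i=e_i'\circ\varphi\in\fa_1^*,\qquad t_j=\ell(\varphi(E_j)),\\
I_j=\{i:\ \lambda_i\text{ is an odd multiple of }e_j\}.
\end{gather*}
The number $t_j$ is the coefficient in $f^*\omega_2$ of the K\"ahler form of the factor containing $H_j$. By \eqref{norm}, tightness says that $\sum_j|t_j|=r_2$.

We first show that $|t_j|\leq|I_j|$. The element $\varphi(E_j)$ is a sum of root vectors for roots $\alpha$ of $\g_2$ with $\alpha\circ\varphi=2e_j$. If such a root involves an index $i\in I_j$, then by parity it is $\pm2e_i'$, or $\pm e_i'\pm e_k'$ with $k\in I_j$. So $\varphi(E_j)=U+V$, where the roots occurring in $U$ are of these two kinds and the roots occurring in $V$ involve no index of $I_j$.

If $\alpha$ occurs in $U$ and $\beta$ is any root involving no index of $I_j$, then $\alpha\pm\beta$ is neither zero nor a root. Hence $U$ and $\theta U$ commute with $V$ and $\theta V$, and with $E_i'$ and $\theta E_i'$ for $i\notin I_j$. It follows that
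\[
\varphi(H_j)=[U,-\theta U]+[V,-\theta V],\qquad\big[[U,-\theta U],U\big]=[\varphi(H_j),U]=2U .
\]
So $U$ defines a disc, and so does $U\pm\sum_{i\notin I_j}E_i'$ for either sign. No root $\pm2e_i'$ occurs in $V$, since this would force $\lambda_i=\pm e_j$ and $i\in I_j$. Lemma \ref{degree} now gives $\ell(U)=t_j$ and
\[
\big|t_j\pm(r_2-|I_j|)\big|\leq r_2
\]
for both signs. This proves $|t_j|\leq|I_j|$.

The sets $I_j$ are disjoint subsets of $\{1,\dots,r_2\}$, and $\sum|t_j|=r_2$. Therefore $|t_j|=|I_j|$ for all $j$, and every $\lambda_i$ is an odd multiple of some $e_j$.

Fix a simple factor of $\g_1$ other than $\mathfrak{su}(1,1)$, and let $J$ be the set of $j$ for which $H_j$ lies in it. We claim that $\lambda_i=\pm e_j$ whenever $j\in J$ and $i\in I_j$. The argument is a root string version of the doubling of weights used in \cite{HO}. Among these pairs $(i,j)$ choose one with $\lambda_i=\pm de_j$ and $d>0$ largest. Then $2de_j$ is a weight of $\fa_1$ on $\g_2$. The factor has a root $\beta$ equal to $e_j$ or $e_j-e_k$. Since $2de_j$ is positive on the coroot of $\beta$, the form $2de_j-\beta$ is also a weight.

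Every nonzero weight is $\pm\lambda_a$ or $\pm\lambda_a\pm\lambda_b$, where $a=b$ is allowed. The coefficient of $e_j$ in $2de_j-\beta$ is the odd number $2d-1$. So exactly one summand is a multiple of $e_j$, and it equals $(2d-1)e_j$. By the choice of $d$ we get $2d-1\leq d$. Thus $d=1$, as claimed.

For $j\in J$ we now have $\varphi(H_j)=\sum_{i\in I_j}\pm H_i'$. By invariance, on the chosen factor $f$ multiplies the metric by $|I_j|$ and the K\"ahler form by $t_j=s|I_j|$, where $s=\pm1$. Let $J_1,J_2$ be the complex structures. For $X$ tangent to the factor,
\[
|df(J_1X)-sJ_2\,df(X)|^2=2|I_j|\,|X|^2-2s\,f^*\omega_2(X,J_1X)=0 .
\]
So $f$ is holomorphic in this factor if $s=1$ and antiholomorphic if $s=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The reduction to simple factors of the Zariski closure follows the pattern of \cite{Poz}. Maximality gives $\|\rho^*\kappa_2\|=\|\kappa_2\|$, so Theorem \ref{structure} applies. The reductive group $L$ has a totally geodesic orbit $\Y=\Y_1\times\dots\times\Y_q$ in $\X_2$, with irreducible Hermitian factors. It acts on $\Y$ through $L_1\times\dots\times L_q$, where $L_i$ is the identity component of the isometry group of $\Y_i$.

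Write $G_1=\prod_aG^a$, so that the groups $\Gamma\cap G^a$ are irreducible lattices whose product has finite index in $\Gamma$. Put $\Gamma_a=\Gamma\cap G^a\cap\rho^{-1}(L)$ and $\Gamma'=\prod_a\Gamma_a$. Then $\Gamma'$ is normal and of finite index in $\Gamma$, and $\rho$ induces homomorphisms $\rho_i\colon\Gamma'\to L_i$ with Zariski dense images.

We check that each $\rho_i$ is maximal. Write $\omega_2|_\Y=\sum s_i\omega_{\Y_i}$, so that $\rho^*\kappa_2=\sum s_i\rho_i^*\kappa_{L_i}$ on $\Gamma'$. By \eqref{norm},
\[
\pi r_2=\|T\rho^*\kappa_2\|\leq\sum|s_i|\,\|T\rho_i^*\kappa_{L_i}\|\leq\pi\sum|s_i|\rk\Y_i\leq\pi r_2 ,
\]
so equality holds throughout. If some $s_i$ were zero, the inclusion in $G_2$ of the product of the other noncompact simple factors of $L$ would preserve the norm of $\kappa_2$. Its centralizer contains the $i$th factor, which contradicts Theorem \ref{structure}. So all $s_i$ are nonzero and all $\rho_i$ are maximal.

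Next we extend $\rho_i$ to $G_1$. The Zariski closures of the groups $\rho_i(\Gamma_a)$ are commuting normal subgroups of a simple adjoint group, so only one of them is nontrivial. Thus $\rho_i$ factors through a single $\Gamma_a$. Transfer commutes with pullback by the projection to a factor, and this pullback is isometric. So $\rho_i|_{\Gamma_a}$ is a maximal representation of the lattice $\Gamma_a<G^a$. If $G^a$ has rank at least two, it extends by Theorem \ref{margulis}.

Otherwise $G^a=\PU(n,1)$, and $n\geq2$ by the assumption on $\Gamma$. The class $\alpha=\rho_i^*\kappa_{L_i}\in H^2_b(\Gamma_a)$ satisfies $\|T\alpha\|=\|\kappa_{L_i}\|\geq\|\alpha\|$. By Lemma \ref{extremal}, $\alpha$ is $\pm\rk\Y_i$ times the restriction of the K\"ahler class of $G^a$. Its cocycle is a nonzero multiple of $c_0$, whose essential range is an interval. So $L_i$ is not of tube type, by Theorem \ref{kahler}(1). The inclusion $\Gamma_a\to G^a$ has Zariski dense image by Borel's density theorem, and $G^a$ is not of tube type. By Theorem \ref{kahler}(2), $\rho_i|_{\Gamma_a}$ extends to an isomorphism $G^a\to L_i$.

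In both cases $\rho_i$ extends to a continuous surjection $G_1\to L_i$. This surjection is the projection to a simple factor followed by an isomorphism, so it induces an equivariant totally geodesic map $\X_1\to\Y_i$. Together these maps give a $\Gamma'$-equivariant totally geodesic map $f\colon\X_1\to\Y\subset\X_2$.

Let $f'$ be another $\Gamma'$-equivariant totally geodesic map. The function $\delta(x)=d(f(x),f'(x))$ is convex and $\Gamma'$-invariant. By Poincar\'e recurrence, on almost every geodesic it is bounded along a sequence tending to each end, and hence is constant on that geodesic. By continuity $\delta$ is constant.

Suppose that $\delta>0$. The images of any geodesic under $f$ and $f'$ are parallel, so they lie in a common flat. Hence the ray from $f(x)$ through $f'(x)$ ends at a point at infinity that does not depend on $x$. This point is fixed by $\rho(\Gamma')$, so $L$ lies in a proper parabolic subgroup. Being reductive, $L$ lies in a Levi factor of it, and this has noncompact center. That contradicts Theorem \ref{structure}, so $f'=f$.

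For $\gamma\in\Gamma$ the map $\rho(\gamma)^{-1}\circ f\circ\gamma$ is totally geodesic and $\Gamma'$-equivariant, so it equals $f$. Thus $f$ is $\rho$-equivariant, and it is tight because $\rho$ is maximal. This proves (1), and (2) follows from Lemma \ref{holo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Choose a torsion-free normal subgroup of finite index in $\Gamma$. It embeds as a lattice in $\PU(n,1)$, and Theorem \ref{main} gives a map $f$ for it. By uniqueness, $f$ is $\Gamma$-equivariant. Since $G_2$ is linear, the Lie algebra homomorphism of $f$ integrates to $\sigma\colon\SU(n,1)\to G_2$.

The element $\chi(\gamma)=\sigma(\gamma)^{-1}\rho(\gamma)$ lies in the compact group of isometries that fix the image of $f$ pointwise. This group commutes with the transvections along the image of $f$, which generate the image of $\sigma$. Hence $\chi$ is a homomorphism. The last assertion holds because a tight embedding into a space of tube type has a domain of tube type \cite{BIW09}.
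\end{proof}

\section{Appendix}

We include a proof of the standard fact used in Lemma \ref{ratner}. The notation is that of Subsection \ref{chains}.

\begin{lma}\label{intermediate}
Let $L$ be a closed connected proper subgroup of $\SU(n,1)$ that contains $R$. Then $L$ preserves a proper subspace $W\supset P$ and contains $\SU(W)$.
\end{lma}

\begin{proof}
Choose a basis $p_1,p_2$ of null vectors of $P$ with $\langle p_1,p_2\rangle=i$, the form being linear in the first variable. Then $R=\mathrm{SL}(P_\R)$, where $P_\R$ is the real span of $p_1$ and $p_2$. For $p\in P_\R$ and $u\in P^\perp$ put
\[
X_{p,u}(v)=\langle v,p\rangle u-\langle v,u\rangle p .
\]
This identifies $\fq$ with $P_\R\otimes_\R P^\perp$ as an $R$-module.

Let $\fr$ be the Lie algebra of $R$ and $\fz$ its centralizer, which acts on $P$ by scalars. Then $\g=\fr\oplus\fz\oplus\fq$ is the isotypic decomposition under $R$. As $P_\R$ is absolutely irreducible, the Lie algebra of $L$ is
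\[
\fl=\fr\oplus(\fl\cap\fz)\oplus(P_\R\otimes_\R U)
\]
for some real subspace $U\subset P^\perp$.

For a unit vector $u\in U$, the bracket $Y=[X_{p_1,u},X_{p_2,u}]$ acts by $-i$ on $P$, by $2i$ on $u$, and by $0$ on the orthogonal complement of $P\oplus\C u$. Hence $[Y,X_{p_1,u}]=3X_{p_1,iu}$, so $U$ is a complex subspace.

Put $W=P\oplus U$. The subspaces $\fr$ and $P_\R\otimes U$ generate $\mathfrak{su}(W)$. So $L\supset\SU(W)$, and $W$ is proper. Finally $\fl\cap\fz$ normalizes $P_\R\otimes U$ and therefore preserves $U$. Thus $L$ preserves $W$.
\end{proof}

\end{document}
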